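\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\im}{{\rm i}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fe}{{\mathfrak e}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\ch}{{\mathsf q}}
\numberwithin{equation}{section}

\begin{document}

\title{On small energy stabilization in the NLKG with a trapping potential for almost every mass}
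\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the complex cubic Klein Gordon equation in $\R^3$ with a Schwartz potential whose eigenvalues are simple and for which $0$ is a regular point. Cuccagna, Maeda and Phan showed that small solutions split into a standing wave and a free wave, assuming a nonresonance condition and a Fermi Golden Rule. We prove that for every such potential the same holds, with neither assumption, for all masses outside a closed null set. This set is countable if the potential decays exponentially. For a fixed mass, the result holds for an open and dense set of potentials. We also prove that the excited states are unstable.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper is about the small solutions of the nonlinear Klein Gordon equation (NLKG)
\begin{equation}\label{eq:NLKG}
\begin{cases}
\dot u=v,\qquad \dot v+(H+m^2)u+|u|^2u=0,\\
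(u(0),v(0))\in H^1(\R^3,\C)\times L^2(\R^3,\C),
\end{cases}
\qquad H=-\Delta+V .
\end{equation}
Each simple eigenvalue of $H$ generates two families of small standing waves. Cuccagna, Maeda and Phan \cite{CMP} proved that every small solution is asymptotically the sum of at most one standing wave and of a free wave. Besides two conditions on $H$, they assume a nonresonance condition and a nonlinear Fermi Golden Rule (FGR). The latter asks that a quadratic form, built from the coefficients of a Birkhoff normal form, dominate all the minimal resonant monomials. We show that, for each potential, these two assumptions can be dropped for almost every $m$.

The FGR goes back to Sigal \cite{Sigal} and to Soffer and Weinstein \cite{SW}. It is a hypothesis in the work of Bambusi and Cuccagna \cite{BC} on real solutions and in that of Cuccagna and Maeda \cite{CM1,CM2} on the Schr\"odinger equation. It remains one in later results on decay rates \cite{LLY,Fan} and in dimension one \cite{CMS,CDKP}. It has been verified for some specific models, see for instance \cite{LPPSS}. The genericity statements in \cite{BC,CM2} use the higher Taylor coefficients of the nonlinearity as free parameters, in \cite{BC} together with the mass. These coefficients are not available in \eqref{eq:NLKG}. We know of no earlier proof of a generic FGR of arbitrary order for a fixed nonlinearity.

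Our hypotheses are the first two of \cite{CMP}.
\begin{itemize}
\item[(H1)] $V\in\cS(\R^3,\R)$.
\item[(H2)] The eigenvalues $e_1<\dots<e_n<0$ of $H$ are simple, and $0$ is neither an eigenvalue nor a resonance.
\end{itemize}
We write $e_j=-\kappa_j^2$ with $\kappa_j>0$, and always take $m>\kappa_1$. If $n=0$ we put $\kappa_1=0$, and all that follows reduces to small data scattering. Let $\phi_j$ be real normalized eigenfunctions, $\omega_j=\sqrt{m^2-\kappa_j^2}$ and $\omega=(\omega_1,\dots,\omega_n)$. Capital indexes run from $1$ to $2n$, with
\[
\lambda_j=\omega_j,\qquad \lambda_{j+n}=-\omega_j,\qquad \phi_{j+n}=\phi_j,\qquad \kappa_{j+n}=\kappa_j .
\]
The following is \cite[Proposition 1.1]{CMP}.

\begin{proposition}[Bound states]\label{prop:bound}
For each $J$ and each small $z\in\C$, the equation
\[
(H+m^2)Q_{Jz}+|Q_{Jz}|^2Q_{Jz}=\lambda_{Jz}^2Q_{Jz},\qquad Q_{Jz}-z\phi_J\perp\phi_J,
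\]
has a locally unique branch of solutions, smooth in $z$, with $Q_{Jz}=z\phi_J+O(|z|^3)$ in $\cS$ and $\lambda_{Jz}=\lambda_J+O(|z|^2)$. Both $Q_{Jz}/z$ and $\lambda_{Jz}$ are real valued smooth functions of $|z|^2$.
\end{proposition}

We set $\Phi_J[z]=(Q_{Jz},\im\lambda_{Jz}Q_{Jz})$ for $z\in\C$, and $\Phi[z]=\sum_J\Phi_J[z_J]$ for $z\in\C^{2n}$. A pair $(p,q)$ is admissible if $2/p+3/q=3/2$ and $2\le q\le6$. Our main result is the following.

\begin{theorem}\label{thm:main}
Assume \textup{(H1)--(H2)}. There is a relatively closed set $\mathcal N_V\subset(\kappa_1,\infty)$ of Lebesgue measure zero, countable if $V$ decays exponentially, with the following property. For each $m\notin\mathcal N_V$ there are $\epsilon_0,C>0$ such that, if $\epsilon:=\|(u(0),v(0))\|_{H^1\times L^2}<\epsilon_0$, the solution of \eqref{eq:NLKG} can be written for $t\ge0$ as
\[
(u(t),v(t))=\Phi[z(t)]+\mathbf A(t)+(\eta(t),\xi(t)),
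\]
where:
\begin{itemize}
\item[\textup{(1)}] $|z(t)|\le C\epsilon$ and $|\dot z_J-\im\lambda_Jz_J|\le C\epsilon^3$; the limits $\rho_{+J}=\lim_{t\to\infty}|z_J(t)|$ exist, and at most one of them is nonzero;
\item[\textup{(2)}] $\mathbf A(t)\to0$ in $\cS\times\cS$;
\item[\textup{(3)}] for all admissible $(p,q)$,
\[
\|(\eta,\xi)\|_{L^p(\R_+,W^{\frac1q-\frac1p+\frac12,q}\times W^{\frac1q-\frac1p-\frac12,q})}\le C\epsilon;
\]
\item[\textup{(4)}] there is a solution $u_+$ of $\ddot u_+-\Delta u_++m^2u_+=0$ such that
\[
\lim_{t\to\infty}\|(\eta(t),\xi(t))-(u_+(t),\dot u_+(t))\|_{H^1\times L^2}=0 .
\]
\end{itemize}
\end{theorem}

A nonzero $\Phi_J[z]$ is never real valued. Hence for $m\notin\mathcal N_V$ all small real solutions scatter. For the cubic equation with simple eigenvalues, this removes the FGR from the scattering theorem of \cite{BC} as well.

\begin{theorem}\label{thm:generic}
Fix $m>0$. Hypothesis \textup{(H2)} and the conclusion of Theorem \ref{thm:main} hold for all $V$ in an open and dense subset of $\{V\in\cS(\R^3,\R):\ -\Delta+V+m^2>0\}$.
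\end{theorem}

The next theorem contains the instability of the excited states, which was left open in \cite{CMP}. The energy and the charge
\[
E=\int\Big(|v|^2+|\nabla u|^2+(V+m^2)|u|^2+\tfrac12|u|^4\Big)dx,\qquad \ch=\Im\int v\bar u\,dx
\]
are conserved. For $j\le n$ and small $\ch\ge0$, let $E_j(\ch)$ be the energy of the standing wave $\Phi_j[z]$ of charge $\ch$. Put $E_{n+1}(\ch)=2m\ch$.

\begin{theorem}\label{thm:selection}
Let $(V,m)$ be as in Theorem \ref{thm:main} or Theorem \ref{thm:generic}, and consider sufficiently small solutions.
\begin{itemize}
\item[\textup{(1)}] If $\ch>0$ and $E<E_j(\ch)$ for some $j\le n+1$, then $\rho_{+J}>0$ for some $J<j$.
\item[\textup{(2)}] If $z\neq0$ and the data tend to $\Phi_1[z]$, then $\rho_{+1}$ tends to $|z|$.
\item[\textup{(3)}] For $2\le j\le n$ and $z\neq0$, the standing wave $\Phi_j[z]$ is orbitally unstable.
\end{itemize}
The corresponding statements for negative charge follow by complex conjugation.
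\end{theorem}

We obtain Theorem \ref{thm:main} from two independent results. The first shows that very little of the FGR is needed. Fix $J\neq K$, and consider the indexes $\alpha=(\alpha_1,\alpha_2)\in\N_0^2$ with $\alpha_1-\alpha_2=\pm1$. We call $\ell(\alpha)=\min(\alpha_1,\alpha_2)$ the level of $\alpha$, and set $\lambda_\alpha=\alpha_1\lambda_J-\alpha_2\lambda_K$. A formal search for a localized solution in which just the modes $J$ and $K$ are excited leads to the recursion
\begin{equation}\label{eq:rec}
\begin{gathered}
U_{(1,0)}=\phi_J,\qquad U_{(0,1)}=\phi_K,\\
(H+m^2-\lambda_\alpha^2)U_\alpha=-G_\alpha,\qquad G_\alpha=\sum_{\beta+\beta'+\beta''=\alpha}U_\beta U_{\beta'}U_{\beta''} .
\end{gathered}
\end{equation}
Here and below, the sum is over the triples with $\beta_1-\beta_2=\beta_1'-\beta_2'=\alpha_1-\alpha_2$. We say that $\alpha$ is open if $|\lambda_\alpha|>m$. In that case the equation for $U_\alpha$ need not have a Schwartz solution. Consider the following condition, in which $|k|=\sum_j|k_j|$.
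\begin{itemize}
\item[(F)] There is an integer $a\ge1$ such that, with $N=2a+2$ and $N_1=2N(2nN+1)$:
\begin{itemize}
\item[(F1)] $k\cdot\omega\notin\{0,m\}$ for all $k\in\Z^n$ with $0<|k|\le2N_1$;
\item[(F2)] for no pair $J\ne K$ can all the equations \eqref{eq:rec} of level at most $a$ be solved in $\cS$.
\end{itemize}
\end{itemize}

\begin{theorem}\label{thm:cond}
Under \textup{(H1)}, \textup{(H2)} and \textup{(F)}, the conclusion of Theorem \ref{thm:main} holds.
\end{theorem}

Thus one nonzero obstruction for each pair of modes is enough. It may occur at any order, and all the other FGR coefficients may vanish or be linearly dependent. The possibility of using a later coefficient when the first one vanishes is raised, for the Schr\"odinger equation, in \cite{Gang}. The second result is that (F) almost always holds.

\begin{theorem}\label{thm:FGR}
Assume \textup{(H1)--(H2)}. Then \textup{(F)} holds for all $m>\kappa_1$ outside a relatively closed null set, which is countable if $V$ decays exponentially.
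\end{theorem}

We now outline the proofs. For Theorem \ref{thm:cond} we use a refined profile, a notion due to Cuccagna and Maeda \cite{CM2}. Their profile stops at the minimal resonant monomials. Ours continues past them, because we remove from each resonant source everything except its trace on the energy shell. The traces are the only significant forcing for the radiation, and conservation of energy puts them in $L^2$ in time. By (F2) they dominate a power of the distance from the standing waves. No Darboux or Birkhoff transformation is needed.

For Theorem \ref{thm:FGR} we observe that \eqref{eq:rec} depends on $m$ through a single parameter $s$. We continue the obstruction analytically to $s=0$, which formally corresponds to $m=0$. There the source $G_\alpha$ decays at the same exponential rate as the Green function, and this creates a singularity. At level one the model is
\[
\int_1^\infty e^{-sr}\,\frac{dr}{r^2}=1+s\log s+O(s).
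\]
At level $\ell$ there are up to $\ell$ logarithms. The coefficient of the highest power is determined by the tails of the eigenfunctions through a recursion with positive coefficients, so it cannot vanish, whatever $V$ is.

The statement one would like to have is Theorem \ref{thm:main} with $\mathcal N_V$ empty. We have neither a proof nor a counterexample. By Theorem \ref{thm:cond}, a counterexample requires either a relation $k\cdot\omega\in\{0,m\}$ with $k\ne0$, or the vanishing of all the infinitely many obstructions in \eqref{eq:rec} for some pair. We also note that \cite{CMP} does not exclude the relations $k\cdot\omega=0$, so it may cover masses that we do not.

\section{Notation, linear estimates and resonant sets}\label{sec:setup}

\subsection{Notation}

We set $\|g\|_{L^{2,\sigma}}=\|\langle x\rangle^\sigma g\|_{L^2}$, $\Sigma^r=H^r\cap L^{2,r}$ and $B=\sqrt{H+m^2}$. The projections on the continuous and discrete subspaces of $H$ are $P_c$ and $P_d$. The partner of the index $J$ is $J'=J\pm n$. The $J$-th axis of $\C^{2n}$ is the set where $z_L=0$ for all $L\neq J$. We denote by $d(z)$ the second largest of the numbers $|z_1|,\dots,|z_{2n}|$. It is comparable to the distance of $z$ from the union of the axes.

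\subsection{Linear estimates}

We use the following standard consequences of (H1)--(H2), see \cite{Agmon,JK,Yafaev}.
\begin{itemize}
\item $H$ has no positive eigenvalues. The operators $(H-\lambda\mp\im0)^{-1}P_c:L^{2,2}\to L^{2,-2}$ are continuous in $\lambda$ and have norm $O(\langle\lambda\rangle^{-1/2})$.
\item Functions of $H$ given by symbols preserve $\cS$, and $\|\langle x\rangle^{-2}B^{-1}g\|_{H^1}\lesssim\|g\|_{L^{2,-2}}$.
\item The wave operators are complete and, by \cite{Yajima}, bounded on the spaces $W^{r,q}$, $1<q<\infty$.
\item Let $W$ be a wave operator, $\cF_0$ the Fourier transform and $\cF=\cF_0W^*$. Then $\cF$ maps $L^{2,r}$ into $C^{r-2}(\R^3\setminus\{0\})$, and $\cF^*$ maps $C_c^\infty(\R^3\setminus\{0\})$ into $\cS$.
\item Let $\cC h(\theta)=\overline{h(-\theta)}$ on $L^2(S^2)$. For $\varrho>0$ we have $(\cF g)(\varrho\,\cdot)=S(\varrho)\,\cC(\cF\bar g)(\varrho\,\cdot)$. Here $S(\varrho)$, the scattering matrix or its inverse, is unitary, and the kernel of $S(\varrho)-1$ is smooth in all variables.
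\end{itemize}

We need a version of $\cF$ that respects complex conjugation. Fix $\varrho_0>0$. The spectrum of $S(\varrho_0)$ is countable, so for $\varrho$ near $\varrho_0$ we can define $S(\varrho)^{1/2}$ by a fixed branch of the square root with $1^{1/2}=1$. The kernel of $S^{1/2}-1$ is again smooth. Since $\cC S\cC=S^{-1}$, the map $\cC$ preserves the eigenspaces of $S$, and so $\cC S^{-1/2}\cC=S^{1/2}$. Let $\chi$ be a real smooth cutoff with small support, equal to $1$ near $\varrho_0$, and set
\[
\mathrm{Tr}_\varrho g=S(\varrho)^{-1/2}(\cF g)(\varrho\,\cdot),\qquad
\cE h=\cF^*\big[\chi(\varrho)(S(\varrho)^{1/2}h)(\theta)\big].
\]
Then $\mathrm{Tr}_\varrho\cE h=\chi(\varrho)h$, $\mathrm{Tr}_\varrho\bar g=\cC\,\mathrm{Tr}_\varrho g$ and $\cE\cC h=\overline{\cE h}$. We call $h$ real if $\cC h=h$.

On a time interval $[0,T]$ we set
\[
\|\Theta\|_X=\|\Theta\|_{L^\infty L^2}+\|\Theta\|_{L^2W^{-5/6,6}}+\|\Theta\|_{L^2L^{2,-2}} .
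\]
By interpolation, this controls the norm of $L^pW^{\frac1q-\frac1p-\frac12,q}$ for all admissible $(p,q)$.

\begin{lemma}\label{lem:linear}
Let $\dot\Theta=\pm\im B\Theta+P_c(F_0+F_1)+\cE h$ and $\Theta(0)\in P_cL^2$. Then, uniformly in $T$,
\[
\|\Theta\|_X\lesssim\|\Theta(0)\|_{L^2}+\|F_0\|_{L^1L^2}+\|F_1\|_{L^2(L^{2,2}\cap W^{1,6/5})}+\|h\|_{L^2L^2(S^2)} .
\]
If the right hand side is finite for $T=\infty$, then $e^{\mp\im tB}\Theta(t)$ converges in $L^2$.
\end{lemma}

\begin{proof}
The convergence follows by applying the estimate to the tails of the Duhamel integral. For $h=0$ the estimate is known. The unweighted part consists of the Strichartz estimates of \cite{BC}, see also \cite[Lemma 6.2]{CMP}, shifted by half a derivative. The weighted part is Kato's smoothing estimate \cite{Kato66}, which follows from the resolvent bound above and from $(B-\lambda)^{-1}=2\lambda(B^2-\lambda^2)^{-1}+(B+\lambda)^{-1}$.

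Consider the source $\cE h$, with the sign $+$, the other sign being symmetric. The difference $\cE h-W\cF_0^*(\chi h)$ is bounded from $L^2(S^2)$ into $\cS$, so it is a term of type $F_1$. As $W$ is bounded on $L^2$ and $L^6$, it is enough to bound in $L^\infty L^2\cap L^2L^6$ the free retarded wave
\[
\begin{gathered}
w_{\rm ret}(t,x)=\iint 1_{t>t'}\,\varphi(t-t',x\cdot\theta)h(t',\theta)\,d\theta\,dt',\\
\varphi(\tau,y)=\int\chi(\varrho)e^{\im\tau\sqrt{\varrho^2+m^2}+\im\varrho y}\varrho^2d\varrho ,
\end{gathered}
\]
where $h$ is extended by zero. The $L^\infty L^2$ bound follows from Plancherel's theorem in $x$ and in $t'$.

Let $w$ be the same integral without $1_{t>t'}$. It is a free wave with bounded frequencies, so $\|w\|_{L^2L^6}\lesssim\|w(0)\|_{L^2}\lesssim\|h\|_{L^2L^2}$. Let $w_1$ be the integral with $1_{x\cdot\theta<0}$ in place of $1_{t>t'}$. For $\theta'\in S^2$ and $r>0$, $w_1(t,r\theta')$ is the negative frequency part of the function $\R\ni r\mapsto w(t,r\theta')$. The Hilbert transform is bounded on $L^6(\R,r^2dr)$, because $-1<2<5$. Hence $\|w_1\|_{L^2L^6}\lesssim\|w\|_{L^2L^6}$.

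Finally, $1_{\tau>0}\neq1_{y<0}$ only if $\tau y\ge0$, and there $|\varphi|\lesssim\langle\tau\rangle^{-2}\langle y\rangle^{-2}$ by nonstationary phase. The operator on $S^2$ with kernel $\langle r\theta'\cdot\theta\rangle^{-2}$ has norm $O(\langle r\rangle^{-1})$ from $L^2$ to $L^2$ and $O(\langle r\rangle^{-1/2})$ from $L^2$ to $L^\infty$. Its norm from $L^2$ to $L^6$ is therefore $O(\langle r\rangle^{-2/3})$, which belongs to $L^6(r^2dr)$. Young's inequality in time now bounds $w_{\rm ret}-w_1$.
\end{proof}

\subsection{Resonant sets and some combinatorics}\label{subsec:comb}

From here to the end of Sect.~\ref{sec:estimates} we assume (F). Let $\bk_1,\dots,\bk_n$ be the standard basis of $\Z^n$ and let $\bk_{j+n}=-\bk_j$, so that $\lambda_J=\bk_J\cdot\omega$. By a \emph{monomial} we always mean $\fm=z^\mu\bar z^\nu$ with $|\mu|=|\nu|+1$. Its \emph{type} is $k=\sum_J(\mu_J-\nu_J)\bk_J$, and $|k|\le\deg\fm$.

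We call a type $k$ with $|k|<N_1$ open if $|k\cdot\omega|>m$. For such $k$, let $\cE_k=\cE_{-k}$ be the operator $\cE$ associated with $\varrho_0=\sqrt{(k\cdot\omega)^2-m^2}$. By (F1) we can choose the cutoffs $\chi_k$, $\chi_{k'}$ with disjoint supports whenever $k'\ne\pm k$.

\begin{lemma}\label{lem:split}
Let $k$ be a type with $|k|<N_1$, let $\Lambda\in\R$ be close to $k\cdot\omega$, and let $g\in\cS$ be real. The equation
\begin{equation}\label{eq:split}
(B^2-\Lambda^2)c-2\lambda_Ly\phi_L-\cE_kh=g
\end{equation}
has a unique real solution $(c,y,h)\in\cS\times\R\times C^\infty(S^2)$, with the following conventions. The term $h$ is present only if $k$ is open. The term $y$ is present only if $k=\bk_L$ for some $L$, and then we require $c\perp\phi_L$.

The solution is linear in $g$ and smooth in $(\Lambda,g)$, and $y$ does not depend on $\Lambda$. For $r\ge5$, the operator $g\mapsto c$ from $\Sigma^r$ to $H^{r+2}$ is $C^{r-4}$ in $\Lambda$. If $k$ is not open, $H^{r+2}$ can be replaced by $\Sigma^r\cap H^{r+2}$.
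\end{lemma}

\begin{proof}
If $k$ is neither open nor one of the $\bk_L$, then $\Lambda^2$ is in the resolvent set of $B^2$, by (F1). If $k=\bk_L$, the component along $\phi_L$ determines $y$, and $B^2-\Lambda^2$ is invertible on $\phi_L^\perp$.

Let $k$ be open and $\varrho_1=\sqrt{\Lambda^2-m^2}$. Taking the trace at $\varrho_1$ forces $h=-\mathrm{Tr}_{\varrho_1}g$. Then
\[
c=(B^2-\Lambda^2)^{-1}(1-\cF^*\chi_k\cF)g+\cF^*\Big[\chi_k(\varrho)S(\varrho)^{1/2}\,\frac{\mathrm{Tr}_\varrho g-\mathrm{Tr}_{\varrho_1}g}{\varrho^2-\varrho_1^2}\Big].
\]
The first term is a symbol of $H$ applied to $g$. In the second, the bracket has compact support, and it is $C^{r-3}$ in $(\varrho,\theta,\varrho_1)$ when $g\in\Sigma^r$. This gives all the claims.
\end{proof}

When an axis $J$ has been fixed, we write $\tau=|z_J|^2$ and $\zeta=(z_L)_{L\ne J}$. A monomial is \emph{reduced} if it is not divisible by $\tau$, and its \emph{transversal degree} is its degree in $(\zeta,\bar\zeta)$. A reduced monomial of transversal degree $j$ has degree at most $2j+1$. The \emph{pure} monomials of the pair $J\neq K$ are $z_J^{\ell+1}\bar z_K^\ell$ and $z_K^{\ell+1}\bar z_J^\ell$.

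\begin{lemma}\label{lem:comb}
Let $\fm$ be a pure monomial of the pair $J\ne K$, of degree $2\ell+1\ge3$. Let $\fm'\ne\fm$ be a monomial of the same type.
\begin{itemize}
\item[\textup{(1)}] If $\fm'$ is reduced for the axis $J$, its transversal degree is larger than that of $\fm$.
\item[\textup{(2)}] We have $\deg\fm'\ge2\ell+1$. If equality holds, then $K\neq J'$ and $\fm'$ vanishes where $z_{J'}=z_{K'}=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Put $v_L=\bk_L-\bk_J$. The type of $z^\mu\bar z^\nu$ is $\bk_J+\sum_{L\ne J}(\mu_L-\nu_L)v_L$. The type of $\fm$ is $\bk_J\pm bv_K$, where $b$ is its transversal degree. So it is enough to find $w\in\R^n$ with $w\cdot v_K>0$ and $w\cdot v_K>|w\cdot v_L|$ for all $L\neq J,K$. We take $w=-\bk_J$ if $K=J'$, and $w=\bk_K-\frac14\bk_J$ otherwise.

(2) The type $k$ of $\fm$ has $|k|=2\ell+1$. Say $\fm=z_J^{\ell+1}\bar z_K^\ell$. A monomial of type $k$ and degree $|k|$ can contain only $z_J,\bar z_{J'},\bar z_K,z_{K'}$. If it contains only $z_J$ and $\bar z_K$, which is automatic when $K=J'$, it equals $\fm$.
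\end{proof}

We call a function \emph{equivariant} if it is a finite sum of terms $c(|z_1|^2,\dots,|z_{2n}|^2)\fm$, with $c$ smooth near $0$ and taking real values in $\R$, $\cS$ or $C^\infty(S^2)$. It has type $k$ if all its monomials do. Given equivariant functions $Y_L=\lambda_Lz_L+O(|z|^3)$ of type $\bk_L$, set
\[
D=\sum_L\big(Y_L\partial_{z_L}-\overline{Y_L}\partial_{\bar z_L}\big).
\]
Thus $\im D$ is the derivative along the flow of $\dot z=\im Y(z)$. The operator $D$ preserves equivariance, types, and the order of vanishing at $0$.

Fix an axis $J$. The reduced monomials of transversal degree at most one are the $z_L$ and the $z_J^2\bar z_L$ with $L\ne J$, and the latter have $|k|=3$. Hence $Y_L=\varpi_L(\tau)z_L+O(|\zeta|^2)$ with $\varpi_L$ real, and $D\tau=O(|\zeta|^2)$. If $\fm$ has transversal degree $j$, it follows that
\begin{equation}\label{eq:diag}
D\big(c(\tau)\fm\big)=\Lambda_\fm(\tau)c(\tau)\fm+O(|\zeta|^{j+1}),\qquad \Lambda_\fm=\sum_L(\mu_L-\nu_L)\varpi_L .
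\end{equation}
Here $\Lambda_\fm(0)=k\cdot\omega$, where $k$ is the type of $\fm$.

\section{The refined profile}\label{sec:profile}

\begin{proposition}\label{prop:profile}
There are equivariant functions $U=\sum_Jz_J\phi_J+O(|z|^3)$ with values in $\cS$, $Y_L$ as above, and $h_k$ of type $k$ with values in $C^\infty(S^2)$, one for each open $k$, with the following properties.
\begin{itemize}
\item[\textup{(1)}] In every seminorm of $\cS$,
\[
\cR:=(B^2-D^2)U+|U|^2U-\sum_k\cE_kh_k=O(d(z)^N).
\]
\item[\textup{(2)}] On the $J$-th axis, $(U,\im DU)=\Phi_J[z_J]$.
\item[\textup{(3)}] Each pair $J\neq K$ has a pure monomial, of degree between $3$ and $2a+1$, whose Taylor coefficient in the corresponding $h_k$ is nonzero.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: a polynomial solution.} Start from $U=\sum z_J\phi_J$, $Y_L=\lambda_Lz_L$ and $h_k=0$. Let $\fm$ have type $k$ and degree at least $3$. Adding $c\fm$ to $U$, $y\fm$ to $Y_L$ if $k=\bk_L$, and $h\fm$ to $h_k$ if $k$ is open, changes $\cR$ by
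\[
\big[(B^2-(k\cdot\omega)^2)c-2\lambda_Ly\phi_L-\cE_kh\big]\fm
\]
and by terms of higher degree. By Lemma \ref{lem:split} and induction on the degree, we achieve $\cR=O(|z|^{N_1})$.

To check (3), regard $z$ and $\bar z$ as independent, and set to zero all the variables except $z_J$ and $\bar z_K$. No pure monomial of degree at least $3$ has type $\bk_L$. Hence on this subspace $D$ reduces to $\lambda_Jz_J\partial_{z_J}-\lambda_K\bar z_K\partial_{\bar z_K}$. So the coefficients of the pure monomials in $U$ solve \eqref{eq:rec}, up to the terms $\cE_kh$. By (F2), these terms cannot all vanish up to level $a$.

\emph{Step 2: one correction along an axis.} Fix $J$ and $0\le j<N$. Suppose that $\cR=O(|\zeta|^j)$ and $\cR=O(|z|^{N'})$, with $N'\ge4N$ even. Write $\cR=\sum r_\fm(\tau)\fm+O(|\zeta|^{j+1})$, where $\fm$ runs over the reduced monomials of transversal degree $j$. As $\deg\fm<2N$, we have $r_\fm=O(\tau^{N'/2-N})$.

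We add to $U,Y,h$ corrections $\delta U=\sum c_\fm(\tau)\fm$, $\sum y_\fm(\tau)\fm$ and $\sum h_\fm(\tau)\fm$, with the conventions of Lemma \ref{lem:split}. Let $D'=D+\delta D$ be the new operator, and let $\Lambda'_\fm$ be the corresponding functions in \eqref{eq:diag}. The latter are real and smooth in $(\tau,y)$. The residual changes by
\[
(B^2-D'^2)\delta U-(\delta D\,D+D'\delta D)U+\big(|U+\delta U|^2(U+\delta U)-|U|^2U\big)-\sum\cE_kh_\fm\fm .
\]
This is $O(|\zeta|^j)$. By \eqref{eq:diag}, its part of transversal degree $j$ contains no $\tau$-derivatives of the unknowns. The new residual is therefore $O(|\zeta|^{j+1})$ exactly when
\begin{equation}\label{eq:fixed}
g_\fm:=(B^2-\Lambda_\fm'^2)c_\fm-2\lambda_Ly_\fm\phi_L-\cE_kh_\fm=-r_\fm(\tau)+F_\fm(\tau,c,y).
\end{equation}
Here $F$ is a polynomial in $(c,y)$ without constant term, whose coefficients are smooth functions of $\tau$ with values in $\cS$. The only exception is a term $-\tau c_{z_J}^3$ when $j=0$, and the type of $z_J$ is not open. At $\tau=0$, the linear part of $F_\fm$ involves only unknowns indexed by monomials of degree smaller than $\deg\fm$, by the computation in Step 1.

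We take $g=(g_\fm)$ as the unknown. Lemma \ref{lem:split} expresses first $y$, hence $\Lambda'$, and then $c$ and $h$, as functions of $(\tau,g)$. So \eqref{eq:fixed} becomes $g=\Psi(\tau,g)$, where $\Psi$ is $C^{r-4}$ from $\R\times\Sigma^r$ to $\Sigma^{r+1}$ for every $r\ge5$. We have $\Psi(0,0)=0$, and $\partial_g\Psi(0,0)$ is strictly triangular. The implicit function theorem gives a solution $g(\tau)$ in $\Sigma^5$ for small $\tau$.

By the gain of regularity, $g(\tau)\in\cS$, and $1-\partial_g\Psi$ is invertible on every $\Sigma^r$ along the solution. So $g$ is smooth with values in $\cS$, and $g=O(\tau^{N'/2-N})$. The corrections are $O(|z_J|^{N'-2N})$, and the new residual is $O(|z|^{N'-2N})$.

\emph{Step 3.} We apply Step 2 for $j=0,\dots,N-1$ on the first axis, then on the second, and so on. There are $2nN$ steps. By the choice of $N_1$, every correction made for the axis $J$ is $O(|z_J|^{2N})$. It therefore vanishes to order $2N$ on the other axes and at the origin, and it affects neither the work done on previous axes nor (3). At the end $\cR$ vanishes to order $N$ on every axis, which is (1). On the $J$-th axis, $\cR=0$ is the equation of Proposition \ref{prop:bound}, and (2) follows.
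\end{proof}

The next two lemmas replace the coercivity assumed in \cite{CMP}. In both, $z$ is small and the norms are those of $L^2(S^2)$.

\begin{lemma}\label{lem:lower}
We have $d(z)^{N-1}\lesssim\sum_k\|h_k(z)\|$.
\end{lemma}

\begin{proof}
Let $|z_J|$ be the largest coordinate and let $|z_K|=d(z)$, $K\ne J$. Take the pure monomial $\fm$ given by Proposition \ref{prop:profile}(3), with type $k$, degree $2\ell+1$ and transversal degree $b$. By Lemma \ref{lem:comb}, $h_k=c(\tau)\fm+\widetilde h$, where $c(0)\ne0$ and $\widetilde h$ vanishes to order $b+1$ on the axis and to order $2\ell+1$ at $0$. Taylor's formula in $\zeta$ gives $\|\widetilde h\|\lesssim d^{b+1}|z|^{2\ell-b}$, whereas $|\fm|\sim d^b|z|^{2\ell+1-b}$. Since $2\ell+1\le N-1$, this proves the lemma in a region $d(z)\le c_0|z|$.

Now let $|\hat z|=1$ and $d(\hat z)\ge c_0$. If $\hat z_J\hat z_{J'}\neq0$ for some $J$, take $K=J'$. Otherwise take any $J\ne K$ with $\hat z_J\hat z_K\ne0$, so that $\hat z_{J'}=\hat z_{K'}=0$. Let $\fm,k,\ell$ be associated with this pair as before. By Lemma \ref{lem:comb}(2), the lowest order Taylor term of $h_k$ is homogeneous of degree $2\ell+1$ and is nonzero at $\hat z$. So $\|h_k(z)\|\gtrsim|z|^{2\ell+1}$ for small $z$ in a cone around $\hat z$. Finitely many such cones cover the region $d(z)\ge c_0|z|$.
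\end{proof}

\begin{lemma}\label{lem:closure}
Set $h_k^{(i)}=(D-k\cdot\omega)^ih_k$. There is an integer $r\geq1$ such that, for every open $k$,
\[
\|h_k^{(r)}(z)\|\lesssim|z|^2\sum_{i<r}\|h_k^{(i)}(z)\|+d(z)^N .
\]
\end{lemma}

\begin{proof}
Fix an axis $J$. Let $P_j$ be the product of the operators $D-\Lambda_\fm(\tau)$ over the reduced monomials of type $k$ and transversal degree $j$. By \eqref{eq:diag}, $P_j$ maps equivariant functions of type $k$ that are $O(|\zeta|^j)$ into functions that are $O(|\zeta|^{j+1})$. Thus $P_{N-1}\cdots P_0h_k=O(|\zeta|^N)$. Multiplying on the left by a power of $D-k\cdot\omega$, we may assume that the number $r$ of factors is the same for all $J$ and $k$.

Each factor has the form $D-k\cdot\omega+O(|z|^2)$, and $D$ preserves the order of vanishing at $0$. Expanding the product gives $h_k^{(r)}+\sum_{i<r}O(|z|^2)h_k^{(i)}=O(|\zeta|^N)$. We use this with $J$ the index of the largest coordinate.
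\end{proof}

\section{Main estimates}\label{sec:estimates}

Since $B^2$ is strictly positive, conservation of energy shows that small solutions are global and stay $O(\epsilon)$ in $H^1\times L^2$. The map $z\mapsto P_d(U,\im DU)$ is a local diffeomorphism at $0$. So we can write uniquely
\begin{equation}\label{eq:coord}
(u,v)=(U(z),\im DU(z))+(\eta,\xi),\qquad P_d\eta=P_d\xi=0 .
\end{equation}
We set $\Theta_\pm=B\eta\pm\im\xi$, $\Theta=(\Theta_+,\Theta_-)$ and $\fe=\dot z-\im Y(z)$. For all times, $|z|+\|\Theta\|_{L^2}\lesssim\epsilon$.

Let $\mathsf n(u)=|u|^2u$, and let a prime denote the differential in $z$. By Proposition \ref{prop:profile}, \eqref{eq:NLKG} becomes
\[
\begin{aligned}
\dot\eta&=\xi-U'\fe,\\
\dot\xi&=-B^2\eta-(\im DU)'\fe-\big(\mathsf n(U+\eta)-\mathsf n(U)\big)-\sum_k\cE_kh_k(z)-\cR .
\end{aligned}
\]
By the inequalities of H\"older and Sobolev,
\[
\|\mathsf n(U+\eta)-\mathsf n(U)-\mathsf n(\eta)\|_{L^{2,2}\cap W^{1,6/5}}+\|P_d\mathsf n(\eta)\|_{L^2}\lesssim\epsilon^2\|\langle x\rangle^{-2}\eta\|_{H^1}\lesssim\epsilon^2\|\Theta\|_{L^{2,-2}} .
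\]
Applying $P_d$ to the system, and then $P_c$, we obtain
\begin{align}
&|\fe|\lesssim\epsilon^2\|\Theta\|_{L^{2,-2}}+d(z)^N,\label{eq:e}\\
&\dot\Theta_\pm=\mp\im B\Theta_\pm\mp\im\sum_k\cE_kh_k(z)+P_c(F_0^\pm+F_1^\pm),\label{eq:Theta}
\end{align}
where $F_0^\pm=\mp\im\,\mathsf n(\eta)$ and
\begin{equation}\label{eq:F}
\|F_0^\pm\|_{L^2}\lesssim\epsilon\|\Theta\|_{W^{-5/6,6}}^2,\qquad
\|F_1^\pm\|_{L^{2,2}\cap W^{1,6/5}}\lesssim\epsilon^2\|\Theta\|_{L^{2,-2}}+d(z)^N .
\end{equation}

\begin{proposition}[Main estimates]\label{prop:main}
If $\epsilon$ is small enough then, on $[0,\infty)$,
\[
\|\Theta\|_X+\sum_k\|h_k(z)\|_{L^2L^2(S^2)}+\|d(z)^{N-1}\|_{L^2}\lesssim\epsilon .
\]
\end{proposition}

We first draw the consequences.

\begin{proof}[Proof of Theorem \ref{thm:cond}]
Put $\mathbf A=(U,\im DU)-\Phi[z]$. The bounds in (1) follow from \eqref{eq:e}, and (3) follows from the bound on $\|\Theta\|_X$. The function $d(z(t))^{N-1}$ is Lipschitz and square integrable, so $d(z(t))\to0$. Since $\mathbf A$ vanishes on the axes, (2) follows. By Lemma \ref{lem:linear}, $e^{\pm\im tB}\Theta_\pm(t)$ converges in $L^2$. Completeness of the wave operators and the invariance principle give (4).

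A free wave tends to $0$ weakly in $H^1\times L^2$, and its first component tends to $0$ in $L^4$. Let $E_{\rm rad}$ and $\ch_{\rm rad}$ be the free energy and the charge of $u_+$. Then
\begin{equation}\label{eq:decouple}
E=E(\Phi[z(t)])+E_{\rm rad}+o(1),\qquad \ch=\ch(\Phi[z(t)])+\ch_{\rm rad}+o(1).
\end{equation}
So $E(\Phi[z(t)])$ converges. If the limit is $0$, then $z(t)\to0$. If not, since $z$ is continuous and $d(z)\to0$, the index $J$ of the largest coordinate is eventually constant, and the other coordinates tend to $0$. As $E(\Phi_J[z_J])$ is strictly increasing in $|z_J|$, the limit of $|z_J(t)|$ exists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:selection}]
We use only the conclusion of Theorem \ref{thm:main}, and follow the energy argument given in \cite{CM1} for the Schr\"odinger equation. At $\Phi_j[z]$ we have $dE=2\lambda_{jz}\,d\ch$, so $E_j'=2\lambda_{jz}<2m$. In particular $E_1<\dots<E_{n+1}$ for small $\ch>0$.

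Let $\ch_\infty$ be the charge of the limiting standing wave. We have $E_{\rm rad}\ge2m|\ch_{\rm rad}|=2m|\ch-\ch_\infty|$. If $\ch>0\ge\ch_\infty$, then \eqref{eq:decouple} gives $E\ge2m\ch$. If $\ch_\infty>0$, the limit lies on a branch $J\le n$, and
\[
E\ge E_J(\ch_\infty)+2m|\ch-\ch_\infty|\ge E_J(\ch)+c|\ch-\ch_\infty|
\]
with $c>0$. This proves (1) and (2).

For (3), we may take $z>0$. Write $Q=Q_{jz}$ and $\lambda=\lambda_{jz}$, and take the data $u=Q+\im\delta\phi_1$, $v=\im\lambda u$. Compared with $\delta=0$, the charge changes by $\lambda\delta^2$, so $E_j(\ch)-2\lambda\ch$ changes by $O(\delta^4)$. On the other hand, $E-2\lambda\ch$ changes by
\[
\delta^2\Big(\omega_1^2-\lambda^2+\int Q^2\phi_1^2\,dx\Big)+O(\delta^4).
\]
The bracket is negative for small $z$. Hence $E<E_j(\ch)$ for small $\delta\ne0$. By (1) the solution converges to a lower branch, so its component along $\phi_j$ eventually becomes $O(|z|^3)$. On the orbit of $\Phi_j[z]$ this component has modulus $|z|$.
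\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
We work on $[0,T]$ with $T<\infty$, where all the norms are finite, and set
\[
M=\epsilon+\epsilon^2\|\Theta\|_X+\epsilon\|\Theta\|_X^2+\|d(z)^N\|_{L^2},\qquad w_k^{(i)}(t)=h_k^{(i)}(z(t)).
\]
We claim that
\begin{equation}\label{eq:flux}
\sum_k\sum_{i<r}\|w_k^{(i)}\|_{L^2}\lesssim M .
\end{equation}
Write $\widehat w(\lambda)=\int_0^Te^{-\im t\lambda}w(t)\,dt$. Let $I_k$ be a small fixed interval centered at $k\cdot\omega$, on which $\chi_k(\sqrt{\lambda^2-m^2})=1$.

Both $\Theta(0)$ and $\Theta(T)$ are $O(\epsilon)$ in $L^2$. So Duhamel's formula for \eqref{eq:Theta}, together with \eqref{eq:F} and Lemma \ref{lem:linear}, gives
\[
\Big\|\int_0^Te^{\pm\im tB}\sum_k\cE_kw_k^{(0)}(t)\,dt\Big\|_{L^2}\lesssim M .
\]
Applying $\cF$ and using the disjointness of the cutoffs, we get
\begin{equation}\label{eq:near}
\|\widehat w_k^{(0)}+\widehat w_{-k}^{(0)}\|_{L^2(I_k)}\lesssim M .
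\end{equation}
Next, $\dot w_k^{(i)}=\im(k\cdot\omega)w_k^{(i)}+\im w_k^{(i+1)}+O(|\fe|)$. Integrating by parts and using \eqref{eq:e},
\begin{equation}\label{eq:chain}
(\lambda-k\cdot\omega)\widehat w_k^{(i)}=\widehat w_k^{(i+1)}+O_{L^\infty_\lambda}(\epsilon)+O_{L^2_\lambda}(M).
\end{equation}
Outside $I_k$, the function $(\lambda-k\cdot\omega)^{-1}$ is in $L^2\cap L^\infty$. Descending from $i=r-1$, we find
\begin{equation}\label{eq:far}
\|\widehat w_k^{(i)}\|_{L^2(\R\setminus I_k)}\lesssim M+\|w_k^{(r)}\|_{L^2},\qquad i<r .
\end{equation}
Since $I_k\cap I_{-k}=\emptyset$, \eqref{eq:near} and \eqref{eq:far} bound $\widehat w_k^{(0)}$ in $L^2(I_k)$ by a multiple of $M+\|w_{-k}^{(r)}\|_{L^2}$. Ascending in \eqref{eq:chain} gives the same bound for all $\widehat w_k^{(i)}$ on $I_k$. By Plancherel's theorem and Lemma \ref{lem:closure},
\[
\sum_k\sum_{i<r}\|w_k^{(i)}\|_{L^2}\lesssim M+\sum_k\|w_k^{(r)}\|_{L^2}\lesssim M+\epsilon^2\sum_k\sum_{i<r}\|w_k^{(i)}\|_{L^2}.
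\]
This proves \eqref{eq:flux}.

By Lemma \ref{lem:lower} and \eqref{eq:flux}, $\|d(z)^N\|_{L^2}\lesssim\epsilon\|d(z)^{N-1}\|_{L^2}\lesssim\epsilon M$. By Lemma \ref{lem:linear}, \eqref{eq:F} and \eqref{eq:flux}, $\|\Theta\|_X\lesssim M$. Therefore $M\lesssim\epsilon+\epsilon M+\epsilon M^2$, uniformly in $T$. Since $M$ is continuous in $T$ and is $O(\epsilon)$ at $T=0$, we conclude that $M\lesssim\epsilon$ for all $T$.
\end{proof}

\section{The Fermi Golden Rule for almost every mass}\label{sec:FGR}

We now assume only (H1)--(H2). Call $m$ nonresonant if $k\cdot\omega\notin\{0,m\}$ for all $k\in\Z^n\setminus\{0\}$. If $j$ is the first index with $k_j\ne0$, then $k\cdot\omega$ is analytic in $m>\kappa_j$, and its derivative is unbounded as $m\downarrow\kappa_j$. Hence all but countably many masses are nonresonant.

Fix a nonresonant $m_0$ and a pair $J\ne K$. Put
\[
\rho_\alpha=\alpha_1\kappa_J+\alpha_2\kappa_K,\qquad s(m)=(\lambda_J-\lambda_K)^2+(\kappa_J+\kappa_K)^2,\qquad s_0=s(m_0).
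\]
The function $s(m)$ is analytic and not constant. From $\lambda_L^2+\kappa_L^2=m^2$ and $(\alpha_1-\alpha_2)^2=1$ we get
\begin{equation}\label{eq:kappa}
m^2-\lambda_\alpha^2=\rho_\alpha^2-\alpha_1\alpha_2\,s=:\kappa_\alpha(s)^2 .
\end{equation}
So \eqref{eq:rec} depends on $m$ only through $s$. We take $\Re\kappa_\alpha>0$ off the cut, and the limit from $\Im s>0$ on it.

Since $\lambda_J\neq\lambda_K$, some indexes are open at $m_0$. Let $\alpha^*$ be one of minimal level. \emph{In this section $\alpha$ denotes either $\alpha^*$ or an index of lower level.} For the latter, $\kappa_\alpha(s)>0$ on $(-\infty,s_0]$. We define recursively
\[
U_\alpha(s)=-(H+\kappa_\alpha(s)^2)^{-1}G_\alpha(s),\qquad \ell(\alpha)\ge1 .
\]
These functions have values in $\cS$, are holomorphic in $\Im s>0$, and are meromorphic near $0$. For $\alpha\ne\alpha^*$ they are meromorphic near $(-\infty,s_0]$, with no pole at $s_0$. By the limiting absorption principle, $U_{\alpha^*}$ extends to real $s$ near $s_0$, continuously in $L^{2,-2}$ and boundedly in $L^\infty$. We shall study the amplitude
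\begin{equation}\label{eq:Gamma}
\Gamma(s,\theta)=-\frac1{4\pi}\int e^{\kappa_{\alpha^*}(s)\theta\cdot x}\big(G_{\alpha^*}(s)+VU_{\alpha^*}(s)\big)dx,\qquad\theta\in S^2 .
\end{equation}
Let $s$ be real and near $s_0$, so that $\kappa_{\alpha^*}$ is imaginary. If the equation for $U_{\alpha^*}$ has a Schwartz solution, this solution is $U_{\alpha^*}(s)$. Then $G_{\alpha^*}+VU_{\alpha^*}=(\Delta-\kappa_{\alpha^*}^2)U_{\alpha^*}$, and $\Gamma(s,\cdot)=0$. Thus $\Gamma(s,\cdot)\neq0$ gives the obstruction required in (F2).

\begin{proposition}\label{prop:Gamma}
The set of real $s$ near $s_0$ with $\Gamma(s,\cdot)=0$ has measure zero. It is finite if $V$ decays exponentially.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:FGR}, \ref{thm:main} and \ref{thm:generic}]
Call $(V,m)$ good if the following hold: (H1)--(H2); for each pair, $\Gamma\neq0$ for some open index of minimal level; and (F1), with $a$ the largest of these levels. A good pair $(V,m)$ satisfies (F). Being good is an open condition, because (H2) and the number of eigenvalues are stable, and all the quantities involved are continuous in $(V,m)$.

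Fix $V$. We cover the nonresonant masses by countably many neighborhoods given by Proposition \ref{prop:Gamma}. It follows that the closed set $\mathcal N_V$ of masses that are not good is null, and countable if $V$ decays exponentially. This proves Theorem \ref{thm:FGR} and, with Theorem \ref{thm:cond}, Theorem \ref{thm:main}.

For Theorem \ref{thm:generic} it remains to show density. By the analytic Fredholm theorem, $0$ is a regular point of $-\Delta+\sigma V$ for all $\sigma$ outside a discrete set. A multiple eigenvalue can then be split by a small perturbation in $C_c^\infty$. Otherwise, by first order perturbation theory, two real orthonormal eigenfunctions would satisfy $\phi\phi'=0$ and $\phi^2=\phi'^2$ everywhere. So (H2) holds on a dense set. Finally, $(\sigma^2V(\sigma\,\cdot),m)$ is good if and only if $(V,m/\sigma)$ is. Under (H2) this is the case for almost every $\sigma$ near $1$.
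\end{proof}

The rest of the section is devoted to Proposition \ref{prop:Gamma}. We write $x=r\theta$, and denote by $R_0(\kappa)$ the convolution with $e^{-\kappa r}/(4\pi r)$.

\subsection{Continuation to small $s$}

\begin{lemma}\label{lem:decay}
Let $U$ be bounded, $U=-R_0(\kappa)(G+VU)$ and $0\le\mu\le\Re\kappa$. Then
\[
\|e^{\mu r}U\|_{L^\infty}\lesssim\|U\|_{L^\infty}+\|\langle x\rangle^3e^{\mu r}G\|_{L^\infty},
\]
uniformly for bounded $\mu$. Moreover, if $|U|\lesssim1$ and $|G|\lesssim\langle x\rangle^ce^{-\mu r}$ with $c\geq0$, then $|U|\lesssim\langle x\rangle^{c+3}e^{-\mu r}$, uniformly for $\mu$ in compact subsets of $(0,\infty)$.
\end{lemma}

\begin{proof}
The weight $w=e^{\mu\min(r,R)}$ satisfies $w(x)e^{-\Re\kappa|x-x'|}\le w(x')$. So $\|wU\|_{L^\infty}\lesssim\|\langle x\rangle^3w(G+VU)\|_{L^\infty}$. Outside a large fixed ball, the contribution of $V$ is absorbed by the left hand side. We then let $R\to\infty$. For the second claim at a point of large modulus $r$, apply the first with $\mu-1/r$ in place of $\mu$.
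\end{proof}

\begin{lemma}\label{lem:gap}
For a triple in the sum defining $G_\alpha$, let $\delta(s)=\kappa_\beta+\kappa_{\beta'}+\kappa_{\beta''}-\kappa_\alpha$. Then $\delta(0)=0$, $\delta'(0)>0$, and $\Re\delta(s)>0$ for $0<s\le s_0$.
\end{lemma}

\begin{proof}
Let $P(s)=(\kappa_\beta+\kappa_{\beta'}+\kappa_{\beta''})^2-\kappa_\alpha^2$. It is concave on $[0,s_0]$, since the geometric mean of two positive affine functions is concave. Also $P(0)=0$, because $\rho_\alpha$ is additive in $\alpha$. So it is enough to show that $P(s_0)>0$.

At $s_0$, the three numbers $\kappa_\beta+\im\lambda_\beta$, $\kappa_{\beta'}+\im\lambda_{\beta'}$, $\kappa_{\beta''}+\im\lambda_{\beta''}$ have the form $m_0e^{\im\vartheta_i}$ with $|\vartheta_i|<\pi/2$. As $\lambda_\alpha$ is additive too,
\[
P(s_0)=m_0^2\Big(\Big|\sum_{i=1}^3e^{\im\vartheta_i}\Big|^2-1\Big)=8m_0^2\prod_{i<j}\cos\frac{\vartheta_i-\vartheta_j}2>0.\qedhere
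\]
\end{proof}

\begin{lemma}\label{lem:continue}
If Proposition \ref{prop:Gamma} fails, then for all small $s>0$
\begin{equation}\label{eq:zero}
\lim_{r\to\infty}re^{\kappa_{\alpha^*}(s)r}U_{\alpha^*}(s)(r\theta)=0,\quad\text{uniformly in }\theta .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega$ be a union of small upper half discs centered at the points of $(0,s_0]$, on which all the $\Re\delta$ are positive. It is connected. By Lemma \ref{lem:decay} and induction on the level, $|U_\alpha|\lesssim e^{-r\Re\kappa_\alpha}$, and $G_\alpha$ decays at a strictly faster exponential rate. These bounds are locally uniform in $\Omega$, and they hold up to the real axis near $s_0$ and at small $s>0$. So $\Gamma(\cdot,\theta)$ is holomorphic in $\Omega$ and continuous up to these parts of the boundary. This is the mechanism behind the classical analyticity of the forward scattering amplitude \cite{Khuri}.

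If $\Gamma(\cdot,\theta)$ vanishes on a set of positive measure near $s_0$, it vanishes in $\Omega$, by the theorem of F.~and M.~Riesz.

Suppose that $V$ decays exponentially. Then, for small $\mu>0$, $R_0(\kappa)V$ is an analytic family of compact operators on $e^{\mu r}L^\infty$ for $\Re\kappa>-\mu$. The operator $1+R_0(\kappa)V$ is invertible at $\kappa=\kappa_{\alpha^*}(s_0)$. So $\Gamma(\cdot,\theta)$ is holomorphic in a full disc around $s_0$, and infinitely many zeros in a smaller disc already force it to vanish in $\Omega$.

In both cases $\Gamma(s,\cdot)=0$ for small $s>0$. For such $s$, the function $e^{\kappa_{\alpha^*}r}(G_{\alpha^*}+VU_{\alpha^*})$ decays rapidly. The formula $U=-R_0(G+VU)$ then shows that the limit in \eqref{eq:zero} equals $\Gamma(s,\theta)$.
\end{proof}

\subsection{Expansion for small $s$ and large $r$}

The poles of the resolvent are simple, and $\ell(\alpha)=\ell(\beta)+\ell(\beta')+\ell(\beta'')+1$. Hence $s^{\ell(\alpha)}U_\alpha(s)$ is holomorphic in a small disc $|s|\le s_1$. For $r\ge1$ set
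\[
f_\alpha(r,\theta,s)=s^{\ell(\alpha)}\,re^{\kappa_\alpha(s)r}U_\alpha(s)(r\theta).
\]
Then \eqref{eq:rec} reads
\begin{equation}\label{eq:f}
\begin{gathered}
-\partial_r^2f_\alpha+2\kappa_\alpha\partial_rf_\alpha=r^{-2}\Delta_\theta f_\alpha-Vf_\alpha+g_\alpha,\\
g_\alpha=-\frac s{r^2}\sum_{\beta+\beta'+\beta''=\alpha}e^{-\delta(s)r}f_\beta f_{\beta'}f_{\beta''} .
\end{gathered}
\end{equation}
There are constants $b,c$ such that, for all $l$,
\begin{equation}\label{eq:apriori}
|\partial_\theta^lf_\alpha|\le C_l\,r^ce^{b|s|r}\quad(|s|\le s_1),\qquad
|f_\alpha|\le Cr^c\quad(0\le s\le s_1).
\end{equation}
This follows by induction on the level from Lemma \ref{lem:decay}. For the first bound we take $\mu=\rho_\alpha-b_\alpha|s|$, with $b_\alpha$ large. For the second we take $\mu=\kappa_\alpha(s)$ and use Lemma \ref{lem:gap}. For the angular derivatives we commute the equation with the generators of rotations. The commutators contain a Schwartz factor, so they do not increase $c$.

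Below, all functions are holomorphic in $|s|\le s_1$ and smooth in $\theta$. For $j\in\R$, let $\cO^j$ be the class of functions $g$ such that, for each $l$ and some $C=C(g,l)$,
\[
|\partial_\theta^lg|\le Cr^{-j}(1+|s|r)^Ce^{b|s|r}.
\]
Let $\cT$ be the space of finite sums of terms
\begin{equation}\label{eq:term}
r^{-j}(\log r)^iF(sr,\theta),\qquad j\in\Z,\ i\in\N_0,
\end{equation}
where $F(y,\theta)$ is entire in $y$ and $|\partial^l_\theta F|\le C(1+|y|)^Ce^{b|y|}$. We call $j$ the \emph{order} of the term. Thus $s=r^{-1}y$ and $r^{-1}$ both have order one, and $\partial_r$ raises the order by one.

We say that $g$ \emph{has an expansion} if $g\in\cT+\cO^j$ for every $j$. The coefficients $F$ are then unique, as one sees by putting $s=y/r$ and letting $r\to\infty$. Products of such functions have expansions, with a larger $b$. Only finitely many products will be taken, so $b$ stays bounded, and we fix $s_1$ so small that $bs_1<\Re\kappa_\alpha$.

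By Taylor's formula, functions of $(s,\theta)$ alone have expansions, and multiplication by them preserves $\cT+\cO^j$ without changing $b$. The factor $e^{-\delta(s)r}=e^{-\delta'(0)y}e^{yO(s)}$ has an expansion too, by Taylor's formula for the second exponential.

\begin{lemma}\label{lem:expansion}
Each $f_\alpha$ has an expansion, and the expansions satisfy \eqref{eq:f} term by term, with $V$ omitted.
\end{lemma}

\begin{proof}
Write $\kappa=\kappa_\alpha$ and
\[
\mathsf Kg(r)=\int_r^\infty e^{-2\kappa(r'-r)}g(r')\,dr',\qquad \mathsf Ig(r)=\int_1^rg(r')\,dr' .
\]
The operator $\mathsf K$ preserves $\cO^j$. On $\cT$ we have $\mathsf K=\sum_{l<L}(2\kappa)^{-l-1}\partial_r^l+(2\kappa)^{-L}\mathsf K\partial_r^L$ for every $L$. So $\mathsf K$ preserves $\cT+\cO^j$. We claim that
\begin{equation}\label{eq:I}
\mathsf I:\cT+\cO^j\to\cT+\cO^{j-3/2}.
\end{equation}

Consider first a term \eqref{eq:term}. Subtract from $F$ a Taylor polynomial, so that the rest of the term is integrable at $r=0$. The polynomial part is integrated explicitly. For the rest, write $\int_1^r=\int_0^r-\int_0^1$. The substitution $r'=\sigma r$ shows that the first integral is in $\cT$, and the second is a function of $(s,\theta)$.

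Next let $g\in\cO^j$, and let $p_0$ be the least integer with $p_0\ge\max(0,j-1)$. Write $g=\sum_{p<p_0}s^pg_p(r,\theta)+s^{p_0}g_*$. Cauchy's estimates on $|s|=s_1/r$ give $g_p=O(r^{p-j})$, with all angular derivatives, and $g_*\in\cO^{j-p_0}$. For $p<p_0$ the function $g_p$ is integrable at infinity. So $s^p\mathsf Ig_p$ is a function of $(s,\theta)$ plus $s^pO(r^{p-j+1})$, and the latter is in $\cO^{j-1}$. Finally, $s^{p_0}\mathsf Ig_*$ satisfies the bounds of $\cO^{j-1}$ up to a factor $\log2r$. This proves \eqref{eq:I}.

We now argue by induction on the level, so that $g_\alpha$ has an expansion. By \eqref{eq:apriori}, $f_\alpha\in\cO^{-c}$ and $Vf_\alpha\in\cO^j$ for all $j$. The same bound excludes the homogeneous solution $e^{2\kappa r}$. Therefore
\[
f_\alpha=f_\alpha|_{r=1}+\mathsf I\mathsf K\big(r^{-2}\Delta_\theta f_\alpha-Vf_\alpha+g_\alpha\big).
\]
If $f_\alpha\in\cT+\cO^j$, the right hand side is in $\cT+\cO^{j+1/2}$. So $f_\alpha$ has an expansion. The computations above show that, on expansions, $\mathsf K$ is the formal inverse of $2\kappa-\partial_r$ and $\mathsf I$ is a formal primitive. This gives the last claim.
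\end{proof}

We expand each $F$ in powers of $y$. The expansion $\widehat f_\alpha$ of $f_\alpha$ becomes a formal sum of terms $c(\theta)s^pr^\nu(\log r)^i$, of order $p-\nu$. Let $\partial_r^{-1}$ be the termwise primitive without constant term, and set
\[
\mathsf T=(2\kappa_\alpha)^{-1}\partial_r^{-1}(\partial_r^2+r^{-2}\Delta_\theta).
\]
The operator $\mathsf T$ lowers the power of $r$ by exactly one and raises the order by at least one. Integrating \eqref{eq:f} once and iterating, we find
\begin{equation}\label{eq:formal}
\widehat f_\alpha=\sum_{l\ge0}\mathsf T^l\big(A_\alpha+(2\kappa_\alpha)^{-1}\partial_r^{-1}\widehat g_\alpha\big),
\end{equation}
where the formal series $A_\alpha(s,\theta)$ does not depend on $r$.

At level zero there is no source and no dependence on $s$. So the expansion of $re^{\kappa_Jr}\phi_J$ is $\sum_l\mathsf T^lA_J$, with $A_J\in C^\infty(S^2)$, and it has no logarithms. If $A_J$ vanished on an open set, so would all the coefficients, and $e^{\kappa_Jr}\phi_J$ would decay rapidly in an open cone. Lemma \ref{lem:UC} in the appendix rules this out. So $A_J$ and $A_K$ are nonzero on open dense sets, and
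\begin{equation}\label{eq:AJAK}
A_JA_K\not\equiv0 .
\end{equation}

\begin{lemma}\label{lem:log}
Let $\ell=\ell(\alpha)$. The expansion $\widehat f_\alpha$ has degree $\ell$ in $\log r$. The coefficient of $(\log r)^\ell$ is
\[
c_\alpha s^{2\ell}A_J^{\alpha_1}A_K^{\alpha_2}+\text{terms of order greater than }2\ell,\qquad\text{with }c_\alpha>0 .
\]
\end{lemma}

\begin{proof}
This holds for $\ell=0$, with $c_\alpha=1$. Let $\ell\ge1$. By induction, $\widehat g_\alpha$ has degree at most $\ell-1$ in $\log r$. The coefficient of $(\log r)^{\ell-1}$ in it is
\begin{equation}\label{eq:topsource}
-s^{2\ell-1}r^{-2}A_J^{\alpha_1}A_K^{\alpha_2}\sum_{\beta+\beta'+\beta''=\alpha}c_\beta c_{\beta'}c_{\beta''}\,e^{-\delta'(0)sr},
\end{equation}
which has order $2\ell+1$, plus terms of higher order.

The operator $\partial_r^{-1}$ raises the degree in $\log r$ only when it produces the power $r^0$, and then by one. In \eqref{eq:formal}, the terms $\mathsf T^lA_\alpha$ have no logarithms. Starting from any term of $\widehat g_\alpha$, the power of $r$ decreases strictly with $l$, so it equals $0$ at most once. Hence $\widehat f_\alpha$ has degree at most $\ell$, and its terms with $(\log r)^\ell$ come only from the terms of $\widehat g_\alpha$ with $(\log r)^{\ell-1}$.

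Those of lowest order come from $l=0$ and from the multiple of $r^{-1}$ in \eqref{eq:topsource}. This gives the claim, with
\[
c_\alpha=\frac1{2\ell\rho_\alpha}\sum_{\beta+\beta'+\beta''=\alpha}\delta'(0)\,c_\beta c_{\beta'}c_{\beta''} .
\]
By Lemma \ref{lem:gap}, $c_\alpha>0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:Gamma}}

Suppose the proposition is false. Let $\alpha=\alpha^*$ and $\ell=\ell(\alpha)\ge1$. By \eqref{eq:AJAK}, there is a spherical harmonic $\mathcal Y$ with
\[
\gamma:=c_\alpha\int_{S^2}A_J^{\alpha_1}A_K^{\alpha_2}\,\mathcal Y\,d\theta\neq0 .
\]
Put $\psi(r,s)=\int f_\alpha\mathcal Y\,d\theta$. By Lemma \ref{lem:continue}, after decreasing $s_1$, we have $\psi(r,s)\to0$ as $r\to\infty$ for $0<s\le s_1$.

For these $s$, \eqref{eq:apriori} and Lemma \ref{lem:gap} give $|g_\alpha|\lesssim r^{3c}e^{-2c_0sr}$ with $c_0>0$, and $|Vf_\alpha|\lesssim_Lr^{-L-1}$ for every $L$. We project \eqref{eq:f} on $\mathcal Y$, apply $\mathsf K$, and integrate from infinity. This gives
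\[
|\psi(r,s)|\lesssim_L\int_r^\infty\big(r'^{-2}|\psi(r',s)|+r'^{3c}e^{-2c_0sr'}+r'^{-L-1}\big)dr' .
\]
By Gronwall's inequality, for $y\ge1$ and $r\ge y/s_1$,
\begin{equation}\label{eq:small}
|\psi(r,y/r)|\lesssim_Lr^{3c+1}e^{-c_0y}+r^{-L}.
\end{equation}
On the other hand, Lemmas \ref{lem:expansion} and \ref{lem:log} give, for $L>2\ell$,
\begin{equation}\label{eq:exp}
\psi(r,y/r)=\sum_{j\le L,\ i\le\ell}r^{-j}(\log r)^iF_{ji}(y)+O_L\big(r^{-L}e^{(b+1)y}\big),
\end{equation}
where the sum is finite and $F_{2\ell,\ell}(y)=\gamma y^{2\ell}$.

Set $r=R\sigma$ with $1\le\sigma\le2$. The functions $\sigma^{-j}(\log\sigma)^i$ are linearly independent on $[1,2]$. Since $\ell$ is the highest power of the logarithm, the coefficient of $\sigma^{-2\ell}(\log\sigma)^\ell$ in \eqref{eq:exp} is exactly $R^{-2\ell}F_{2\ell,\ell}(y)$. Comparing with \eqref{eq:small}, we obtain, for $R\ge y/s_1$,
\[
|\gamma|\,y^{2\ell}\lesssim_LR^{2\ell+3c+1}e^{-c_0y}+R^{2\ell-L}e^{(b+1)y}.
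\]
Take $R=e^{\vartheta y}$, with $\vartheta>0$ so small that $\vartheta(2\ell+3c+1)<c_0$. Then take $L$ so large that $\vartheta(L-2\ell)>b+1$. The right hand side tends to $0$ as $y\to\infty$, which contradicts $\gamma\ne0$. \qed

\appendix

\section{Eigenfunctions in a cone}

Lower bounds for eigenfunctions averaged over whole spheres are classical, see \cite{FHHH}. We need a version localized in direction. The proof adapts to parabolic coordinates the monotonicity method of Kato \cite{Kato59}.

\begin{lemma}\label{lem:UC}
Let $\phi\in\cS$ be real and let $(H+\kappa^2)\phi=0$, with $\kappa>0$. If $e^{\kappa r}\phi$ decays faster than any power of $r$ in an open cone, then $\phi=0$.
\end{lemma}

\begin{proof}
We may assume that the cone contains the positive $x_3$-axis. By Lemma \ref{lem:decay}, $e^{\kappa r}\phi$ is bounded. By elliptic estimates, $\nabla\phi$ satisfies the same bounds as $\phi$, in a smaller cone. Introduce coordinates $y>0$ and $\sigma\in\R^2$ by
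\[
(x_1,x_2)=y\sigma,\qquad x_3=\tfrac12(y^2-|\sigma|^2),\qquad\text{so that}\quad r=\tfrac12(y^2+|\sigma|^2).
\]
Let $\vartheta$ be the polar angle of $\sigma$. We regard $w=y^{1/2}\phi$ as a function of $y$ with values in $L^2(\R^2_\sigma)$. The equation becomes
\[
w''=\mathsf Q(y)w+g,\qquad \mathsf Q(y)=\kappa^2y^2-\Delta_\sigma+\kappa^2|\sigma|^2-y^{-2}\partial_\vartheta^2,
\]
where $g=(2rV-\frac14y^{-2})w$. Thus $\mathsf Q'\le2\kappa^2y$ as a quadratic form, and $\|g\|\lesssim y^{-2}\|w\|$.

We have $e^{\kappa y^2/2}\phi=e^{-\kappa|\sigma|^2/2}e^{\kappa r}\phi$, and $|\sigma|\gtrsim y$ outside the cone. So $e^{\kappa y^2/2}\big(\|w'\|+\langle\mathsf Qw,w\rangle^{1/2}\big)$ decays faster than any power of $y$.

For $\tau\ge1$ and $y\ge2$, let $\varphi'=\sqrt P$ with $P=\kappa^2y^2+\tau(1-1/y)$. Then $\varphi=\kappa y^2/2+O_\tau(\log y)$. Since $P'\ge2\kappa^2y$ and $P''\le2\kappa^2$,
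\[
\varphi'''=\frac{2PP''-P'^2}{4P^{3/2}}\le\frac{\kappa^2\tau}{P^{3/2}}\le\frac\tau{\kappa y^3}.
\]
Put $w_\tau=e^\varphi w$ and $F=\|w_\tau'\|^2+(P-\varphi'')\|w_\tau\|^2-\langle\mathsf Qw_\tau,w_\tau\rangle$. Then
\[
\begin{aligned}
F'&=4\varphi'\|w_\tau'\|^2+\langle(P'-\varphi'''-\mathsf Q')w_\tau,w_\tau\rangle+2\langle e^\varphi g,w_\tau'\rangle\\
&\ge4\kappa y\|w_\tau'\|^2+\tau\Big(\frac1{y^2}-\frac1{\kappa y^3}\Big)\|w_\tau\|^2-\frac C{y^2}\|w_\tau\|\,\|w_\tau'\| .
\end{aligned}
\]
This is nonnegative for $y\ge y_0$, with $y_0$ independent of $\tau$. Since $F\to0$ at infinity, $F\le0$ on $[y_0,\infty)$.

For fixed $y$, however, $P-\varphi''\to\infty$ as $\tau\to\infty$. So $F(y)>0$ for large $\tau$, unless $w(y)=0$. Hence $\phi$ vanishes on the open set $y>y_0$, and $\phi=0$ by unique continuation.
\end{proof}

\end{document}
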